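# Categorical diagonalization of the quantum Casimir

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every semisimple Lie algebra, and over every field, we lift Drinfeld's quantum Casimir operator to an invertible complex and prove that this complex is tightly categorically diagonalizable, with an explicit eigenmap for each highest weight. In types ADE the complex is the full twist of Rickard complexes. This categorifies the isotypic projectors on every 2-representation with finitely many weights. The zero weight of $\mathfrak{sl}_n$ recovers the Elias–Hogancamp diagonalization for Soergel bimodules, and proves their three tightness conjectures.

## 1. Introduction

Elias and Hogancamp [EH2] categorified the isotypic decomposition for Hecke algebras of type $A$ by diagonalizing the full twist. Here we do this for all quantum groups of finite type. We begin with the linear algebra being lifted.

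### 1.1. Complete reducibility

Let $\mathfrak g$ be a semisimple Lie algebra with simple roots $\alpha_i$, $i\in I$. Normalize the invariant form so that short roots have square length $2$. For a weight $\lambda$, set
$$c(\lambda)=(\lambda,\lambda+2\rho),\qquad \operatorname{ht}\lambda=\langle\rho^\vee,\lambda\rangle,\qquad \lambda_i=\langle\alpha_i^\vee,\lambda\rangle .$$
Drinfeld's quantum Casimir operator [Lu, §6.1] is obtained from the quasi-$R$-matrix by applying the antipode to one factor and multiplying. In our conventions it acts on the weight space $V(\lambda)_\mu$ of an irreducible $U_q(\mathfrak g)$-module by $q^{c(\lambda)-c(\mu)}$. The usual proof of complete reducibility rests on these eigenvalues. They separate comparable highest weights, although they do not separate all highest weights.

The Casimir is also a full twist. If $T_{w_0}$ is the braid group operator of the longest element, then [KR]
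$$T_{w_0}^2|_{V(\lambda)_\mu}=(-1)^{2\operatorname{ht}\lambda}\,q^{c(\lambda)-(\mu,\mu)}. \tag{1.1}$$
For $\mathfrak{sl}_n$, on the zero weight space of the $n$-th tensor power of the vector representation, this is the full twist in the Hecke algebra of $S_n$.

### 1.2. The categorification

Fix a field $\Bbbk$, and let $\mathcal U$ be the graded, additive, idempotent complete Khovanov–Lauda–Rouquier 2-category of $\mathfrak g$ [KL3, Ro]. For a finite set $\Pi$ of weights, let $\mathcal U_\Pi$ be the quotient in which $1_\nu=0$ for all $\nu\notin\Pi$. Every 2-representation with finitely many weights factors through some $\mathcal U_\Pi$. Examples include Webster's tensor product categorifications and singular Soergel bimodules in type $A$.

Fix $\Pi$ and a weight $\mu$. Our operators live in the monoidal category $\mathcal A=\mathcal U_\Pi(\mu,\mu)$, with unit $\mathbb 1=1_\mu$. We write its product as juxtaposition, the upward grading shift as $q$, and the leftward homological shift as $[1]$.

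The spectrum will be indexed by
$$\mathcal P=\{\lambda\text{ dominant}\mid V(\lambda)_\mu\neq0,\text{ and all weights of }V(\lambda)\text{ lie in }\Pi\},$$
and the eigenvalues will be
$$\Sigma_\lambda=q^{c(\lambda)-c(\mu)}\,\mathbb 1[2\operatorname{ht}(\lambda-\mu)].$$
For $\lambda\in\mathcal P$, the category $\mathcal A$ acts on the weight category $\mathcal L(\lambda)_\mu$ of the minimal categorification of $V(\lambda)$.

### 1.3. Categorical linear algebra

We use the language of [EH1]. A *diagonalization* of $\Omega\in K^b(\mathcal A)$ consists of *eigenmaps* $a_\lambda\colon\Sigma_\lambda\to\Omega$ and noncontractible complexes $\mathbf P_\lambda\in K^-(\mathcal A)$ with the following properties.

- The $\mathbf P_\lambda$ are orthogonal idempotents up to homotopy.
- The unit $\mathbb 1$ is homotopy equivalent to $\bigoplus\mathbf P_\lambda$ with a triangular twisted differential.
- $\operatorname{Cone}(a_\lambda)\mathbf P_\lambda\simeq0\simeq\mathbf P_\lambda\operatorname{Cone}(a_\lambda)$.

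The diagonalization is *tight* if the image of $\mathbf P_\lambda$ is the whole kernel of $\operatorname{Cone}(a_\lambda)$. As in [EH2, §8], we test this on bounded above complexes. Tightness says that eigenmaps separate irreducibles even when their eigenvalues agree.

### 1.4. The main theorem

In §3 we define a complex $\Omega\in K^b(\mathcal A)$, the *Casimir complex*, by an explicit formula.

**Theorem 1.1.** *Let $\mathfrak g$, $\Bbbk$, $\Pi$ and $\mu$ be arbitrary. Then $\Omega$ is invertible, and it has a diagonalization $\{(\mathbf P_\lambda,a_\lambda)\}_{\lambda\in\mathcal P}$ such that:*

1. *The map $a_\lambda$ acts on $\mathcal L(\lambda)_\mu$ by a homotopy equivalence. In particular, $\Omega$ categorifies the quantum Casimir.*
2. *One has $\mathbf P_\lambda X\simeq X\mathbf P_\lambda$ for all $X\in K^-(\mathcal A)$.*

*Moreover, let $\mathcal A$ act on any additive category $\mathcal V$, and let $M\in K^-(\mathcal V)$.*

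3. *(Tightness.) $\operatorname{Cone}(a_\lambda)M\simeq0$ if and only if $\mathbf P_\lambda M\simeq M$.*
4. *(Minimal polynomial.) $\operatorname{Cone}(a_{\nu_1})\cdots\operatorname{Cone}(a_{\nu_r})M\simeq0$ if and only if $\mathbf P_\lambda M\simeq0$ for all $\lambda\notin\{\nu_1,\dots,\nu_r\}$.*

When $\mathfrak g$ is simply laced, the Rickard complexes $\Theta_i$ satisfy the braid relations [CR, CK]. Let $\operatorname{FT}=\Theta_{w_0}^2$, normalized as in §5.4.

**Theorem 1.2.** *If $\mathfrak g$ is simply laced, then $\operatorname{FT}1_\mu\simeq q^{2(\mu,\rho)}\Omega[2\operatorname{ht}\mu]$. Hence the full twist is tightly diagonalizable.*

We do not prove this comparison in types $BCFG$, because its proof uses an exactness theorem of [HLLY] which is stated only in types $ADE$. Theorem 1.1 does not depend on it.

### 1.5. Tightness for Soergel bimodules

The eigenmaps of [EH2] come from a computation of torus link homology, which does not show whether they distinguish cells with equal eigenvalues. This led to the three conjectures of [EH2, §1.12]. Specializing to the zero weight of $\mathfrak{sl}_n$ proves all three.

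**Corollary 1.3.** *The full twist $\operatorname{FT}_n$ of Soergel bimodules has a $\lambda$-equivalence $\alpha_\lambda$ for each partition $\lambda$ of $n$, such that:*

1. *$\alpha_\lambda$ is not a $\nu$-equivalence for any $\nu\ne\lambda$;*
2. *the resulting diagonalization of $\operatorname{FT}_n$ is tight;*
3. *$\bigotimes_\lambda\operatorname{Cone}(\alpha_\lambda)\simeq0$ in any order, and no factor is redundant.*

### 1.6. Constructing the eigenmaps

It is hard to map into a long product of Rickard complexes, so we start from Drinfeld's formula instead. The degree $m$ part of the quasi-$R$-matrix should lift to a derived tensor product over the KLR algebra $R_m$. The antipode of a connected graded Hopf algebra is an alternating sum over compositions. This suggests assembling $\Omega$ from the pieces
$$\big(F^m\otimes^{\mathbf L}_{R_{m_1}\otimes\cdots\otimes R_{m_k}}E^m\big)[k],\qquad m=m_1+\dots+m_k .$$
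Since $R_m$ has global dimension $m$, such a piece lives in homological degrees $\ge -m-k$.

Now let $n=\operatorname{ht}(\lambda-\mu)$. Among the pieces with $m\le n$, only that of $(1,\dots,1)$ can reach degree $-2n$. It is a Koszul complex, and it has an evident cycle in that degree: $n$ nested cups, multiplied by $dx_1\wedge\dots\wedge dx_n$. A computation on two strands shows that this cycle lifts to $\Omega$. The lift is $a_\lambda$. The innermost region of the cups has weight $\lambda$, and this is the source of tightness.

### 1.7. Relation to other work

Diagonalizing Casimir operators was proposed as a goal in [EH1], with the non-invertible $\mathfrak{sl}_2$ Casimir in mind. We treat Drinfeld's invertible operator instead. The closest earlier result is the main theorem of [EH2]. The last section of that paper observes that $\operatorname{FT}_3$ has a filtration into whose steps the eigenmaps map. Our subcomplexes $\Omega_{\le n}$ play a similar role.

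For $\mathfrak{sl}_2$, Beliakova and Habiro [BH] categorified the ribbon element by a bicomplex, and conjectured a comparison with the squared Rickard complex. Hogancamp, Rose and Wedrich [HRW] obtained such a description of the full twist on two colored strands. In types $ADE$, Halacheva, Licata, Losev and Yacobi [HLLY] showed that $\Theta_{w_0}$ is a perverse equivalence. Their theorem determines the eigenvalues of $\operatorname{FT}$, but gives no eigenmaps. Extremal projectors in type $A$ were obtained from infinite twists by Rozansky [Roz] and Cautis [Ca].

Several of our tools are borrowed. The shape of $\Omega$, and the length filtration used to compute it, come from Alvis–Curtis duality for Hecke algebras [Ka]. The dg algebra of §4.1 and its formality are due to Naisse and Vaz [NV], building on [KK]. Testing complexes on minimal categorifications goes back to [CR, Ro]. The formalism of §6.1 is that of [Ho].

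### 1.8. Structure of the paper

In §2 we give background and develop the cell theory that we need. We define $\Omega$ in §3 and compute its eigenvalues in §4. In §5 we construct the eigenmaps and prove Theorem 1.2. The proof of Theorem 1.1 is completed in §6. Corollary 1.3 and some examples are in §7.

## 2. Categorified quantum groups and their cells

### 2.1. Notation and the basics

We use the cyclic presentation of $\mathcal U$ from [BHLW], with any homogeneous choice of scalars. The following facts are standard [KL3, BHLW].

- **(U1)** The 1-morphisms $E_i$ and $F_i$ are biadjoint up to shift. The left and right mates of a 2-morphism agree.
- **(U2)** Every 1-morphism is a summand of a sum of shifts of monomials $F_{i_1}\cdots F_{i_a}E_{j_1}\cdots E_{j_b}1_\nu$. If $\nu_i<0$, then a shift of $1_\nu$ is a summand of $F_iE_i1_\nu$.
- **(U3)** Graded spaces of 2-morphisms are bounded below and finite dimensional in each degree. The graded endomorphism algebra of $1_\nu$ is generated in positive degrees.
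- **(U4)** The split Grothendieck group, tensored with $\mathbb Q(q)$, is a quotient of the idempotented quantum group.

By (U3), all morphism categories of $\mathcal U_\Pi$ are Krull–Schmidt. Thus bounded complexes have minimal models, and these stay minimal when $\Pi$ is made smaller. We write $X\in K^{\le d}$ if $X$ is homotopy equivalent to a complex in degrees $\le d$, and similarly for $K^{\ge d}$.

Let $R_n=\bigoplus_{\operatorname{ht}\beta=n}R(\beta)$ be the KLR algebra on $n$ strands [KL1, Ro]. It is generated by crossings $\tau_1,\dots,\tau_{n-1}$ and by
$$\operatorname{Pol}_n=R_1^{\otimes n}=\bigoplus_{\mathbf i\in I^n}\Bbbk[x_1,\dots,x_n]e(\mathbf i).$$
Let $\mathbb K_n$ be the total ring of fractions of $\operatorname{Pol}_n$. The polynomial representation embeds $R_n$ in $\mathbb K_n\rtimes S_n$. If $i_j=i_{j+1}$, then $\tau_je(\mathbf i)$ maps to $\pm(x_j-x_{j+1})^{-1}(1-s_j)e(\mathbf i)$. Otherwise it maps to a nonzero polynomial multiple of $s_je(\mathbf i)$.

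**Lemma 2.1.** *The algebra $R_n$ has a resolution of length at most $n$ by finitely generated graded projective bimodules.*

*Proof.* The algebra $R_n$ is finite over a positively graded central polynomial ring on each block, and its graded simple modules are absolutely simple [KL1]. So it has a minimal bimodule resolution with finitely generated terms. The $p$-th term is detected by the groups
$$\operatorname{Ext}^p_{R_n\otimes R_n^{\rm op}}(R_n,\operatorname{Hom}_\Bbbk(L,L'))=\operatorname{Ext}^p_{R_n}(L,L'),$$
for $L,L'$ simple. These vanish for $p>n$, since $R(\beta)$ has graded global dimension $\operatorname{ht}\beta$ in finite type, over any field [Mc, Theorem 4.7]. ∎

Let $F=\bigoplus_iF_i$, and let $E$ be its right adjoint, so that the counit $\varepsilon\colon FE\to1$ has degree zero. The algebra $R_m$ acts on $F^m$ on the right, and through mates on $E^m$ on the left. We number the strands in the order in which the factors of $F^m$ are applied.

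### 2.2. Minimal categorifications

For $\lambda$ dominant, let $\Lambda_n=\bigoplus_{\operatorname{ht}\beta=n}\Lambda(\beta)$ be the quotient of $R_n$ by the elements $x_1^{\lambda_{i_1}}e(\mathbf i)$. We use the following results of [KK, We].

The algebra $\Lambda_n$ is finite dimensional, and it is projective over $\Lambda_{n-1}$ on either side. The categories $\mathcal L(\lambda)_{\lambda-\beta}$ of finitely generated graded projective $\Lambda(\beta)$-modules form a 2-representation of $\mathcal U$ categorifying $V(\lambda)$. Here $F$ is induction, $E$ is restriction, and $R_m$ acts by multiplication on the last $m$ strands. We write $v_\lambda$ for the object $\Bbbk$ of $\mathcal L(\lambda)_\lambda$.

**Lemma 2.2.** *Let $\lambda$ be maximal among the weights with $1_\lambda\neq0$ in $\mathcal U_\Pi$. Then $\lambda$ is dominant, all weights of $V(\lambda)$ lie in $\Pi$, and every object of $\mathcal U_\Pi(\lambda,\lambda)$ is a sum of shifts of $1_\lambda$.*

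*Proof.* Since $E_i1_\lambda=0$ for all $i$, the first and last claims follow from (U2). Let $\nu$ be a weight of $V(\lambda)$. Choose $Y\colon\lambda\to\nu$ in $\mathcal U$ with $Yv_\lambda\ne0$, and let $Y^R$ be its right adjoint. Then $Y^RYv_\lambda\neq0$. By (U2) and Krull–Schmidt, $Y^RY$ has a shift of $1_\lambda$ as a summand. Hence $\nu\in\Pi$. ∎

### 2.3. Detecting complexes

**Proposition 2.3.** *Let $X\in K^b(\mathcal A)$. If $XL\in K^{\le0}$ for all $\lambda\in\mathcal P$ and all $L\in\mathcal L(\lambda)_\mu$, then $X\in K^{\le0}$. The same holds for $K^{\ge0}$. In particular, if $X$ kills every $\mathcal L(\lambda)_\mu$, then $X\simeq0$.*

*Proof.* We induct on $|\Pi|$, and may assume that $\mathcal U_\Pi\ne0$ and that $X$ is minimal. Suppose that its top degree is $d>0$. Choose $\lambda$ as in Lemma 2.2. By induction, $X^d$ vanishes in $\mathcal U_{\Pi\smallsetminus\{\lambda\}}$. So it is a summand of a sum of composites $YZ$, with $Z\colon\mu\to\lambda$ and $Y\colon\lambda\to\mu$. By adjunction,
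$$\operatorname{Hom}(YZ,X[d])\cong\operatorname{Hom}(1_\lambda,Y^RXZ^L[d]). \tag{2.1}$$

The minimal model of $Y^RXZ^L$ consists of shifts of $1_\lambda$. The entries of its differential have positive degree, so they act by zero on $v_\lambda$. The hypothesis gives $Y^RXZ^Lv_\lambda\in K^{\le0}$; if $\lambda\notin\mathcal P$, this complex is zero. Hence the minimal model lies in degrees $\le0$, and (2.1) vanishes.

It follows that the inclusion $X^d\to X[d]$ is null-homotopic, which contradicts minimality. For $K^{\ge0}$, argue in the same way with the projection onto the bottom term. The last claim follows by applying the first to all shifts of $X$. ∎

Define $\operatorname{supp}X$ to be the set of $\lambda\in\mathcal P$ such that $X$ does not kill $\mathcal L(\lambda)_\mu$. Let $U\subset\mathcal P$ be an upper set for the dominance order. The *cell ideal* $\mathcal I_U\subset\mathcal A$ consists of the summands of sums of 1-morphisms which pass through a weight in $U$.

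**Corollary 2.4.** *A complex $X\in K^b(\mathcal A)$ is homotopy equivalent to a complex in $\mathcal I_U$ if and only if $\operatorname{supp}X\subset U$. Consequently $\mathcal I_{\mathcal P}=\mathcal A$ and $\mathcal I_U\mathcal I_V\subset\mathcal I_{U\cap V}$.*

*Proof.* For $\lambda\in\mathcal P$, the module $V(\lambda)$ has a weight in $U$ exactly when $\lambda\in U$. This gives one direction. For the other, apply Proposition 2.3 in $\mathcal U_{\Pi\smallsetminus U}$ to the minimal model of $X$. ∎

## 3. The Casimir complex

### 3.1. Hochschild complexes

Let $\widehat{\mathcal A}$ be the category of all projective graded $\mathcal A$-modules. It is the completion of $\mathcal A$ under direct sums and summands, and the monoidal structure extends to it. Acyclic bounded above complexes in $\widehat{\mathcal A}$ are contractible.

If $M\in\mathcal A$ carries a bimodule structure over a graded algebra $A$, let $C(A;M)\in K^-(\widehat{\mathcal A})$ be its Hochschild complex. This has $M\otimes A^{\otimes p}$ in degree $-p$, with elements written $(z|a_1|\cdots|a_p)$.

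The object $M_m=F^mE^m1_\mu$ is an $R_m$-bimodule, and it vanishes for large $m$. For a composition $\mathbf m=(m_1,\dots,m_k)$ of $m$ into $k\geq0$ positive parts, put
$$R_{\mathbf m}=R_{m_1}\otimes\dots\otimes R_{m_k}\subset R_m,\qquad C_{\mathbf m}=C(R_{\mathbf m};M_m).$$
The factor $R_{m_1}$ acts on the innermost strands. The empty composition gives $C_\varnothing\simeq\mathbb 1$.

We can replace the bar resolution of $R_{\mathbf m}$ by the tensor product of the resolutions from Lemma 2.1. This shows that, up to homotopy,
$$C_{\mathbf m}\text{ is a complex over }\mathcal A\text{ in degrees }[-m,0]. \tag{3.1}$$

### 3.2. The definition

There are $k$ face maps out of $C_{\mathbf m}$. For $1\le j<k$, the *merge*
$$\partial_j\colon C_{\mathbf m}\to C_{(m_1,\dots,m_j+m_{j+1},\dots,m_k)}$$
is induced by the inclusion of algebras. The *cap* $\partial_0\colon C_{\mathbf m}\to C_{(m_2,\dots,m_k)}$ is given by
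$$(z\,|\,a_1\otimes b_1|\cdots|a_p\otimes b_p)\mapsto\big(\varepsilon_{m_1}(za_1\cdots a_p)\,|\,b_1|\cdots|b_p\big).$$
Here $a_s\in R_{m_1}$, $b_s\in R_{(m_2,\dots,m_k)}$, and $\varepsilon_{m_1}$ is the counit applied to the inner factor $F^{m_1}E^{m_1}$.

By the definition of mates, $\varepsilon_{m_1}(az)=\varepsilon_{m_1}(za)$ for $a\in R_{m_1}$. Also, $\varepsilon_{m_1}$ commutes with the actions on the outer strands. So $\partial_0$ is a chain map. The identities $\partial_i\partial_j=\partial_{j-1}\partial_i$ for $i<j$ hold strictly. For $(i,j)=(0,1)$ this says that $\varepsilon_{m_1+m_2}=\varepsilon_{m_2}\varepsilon_{m_1}$, and the other cases are immediate.

**Definition 3.1.** The *Casimir complex* is the total complex
$$\Omega=\bigoplus_{k\ge0}\ \bigoplus_{\mathbf m=(m_1,\dots,m_k)}C_{\mathbf m}[k],$$
in which the differential is twisted by $\sum_j(-1)^j\partial_j$. The compositions of size at most $n$ span a subcomplex $\Omega_{\le n}$.

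Only finitely many summands are nonzero, so (3.1) lets us regard $\Omega$ as an object of $K^b(\mathcal A)$.

## 4. The eigenvalues

Fix $\lambda\in\mathcal P$, and put $\beta=\lambda-\mu$ and $n=\operatorname{ht}\beta$. The goal of this section is the following computation.

**Theorem 4.1.** *The cohomology of $\Omega\,\Lambda(\beta)$ is isomorphic to $\Sigma_\lambda\Lambda(\beta)$ as a bigraded vector space.*

We will replace $\Lambda_n$ by a dg algebra with a basis indexed by signed permutations. This turns $\Omega$ into a Coxeter complex of type $B_n$.

### 4.1. A model for cyclotomic quotients

The results of this subsection are due to [NV]. We include proofs, since we need them in a particular form.

Consider the dg algebra $(\mathbb K_n\otimes\bigwedge(\xi_1,\dots,\xi_n))\rtimes S_n$. The $\xi_j$ have homological degree $-1$, they are permuted by $S_n$, and $d(\xi_je(\mathbf i))=x_j^{\lambda_{i_j}}e(\mathbf i)$. Let $T_n$ be the dg subalgebra generated by $R_n$ and $\tau_0:=\xi_1$.

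The element $\tau_0$ squares to zero. It commutes with $\operatorname{Pol}_n$ and with $\tau_j$ for $j\ge2$. We also have
$$\tau_0\tau_1\tau_0\tau_1+\tau_1\tau_0\tau_1\tau_0=0. \tag{4.1}$$
Indeed, if $i_1\ne i_2$, then $\tau_1\tau_0\tau_1e(\mathbf i)$ is a polynomial multiple of $\xi_2e(\mathbf i)$. If $i_1=i_2$, let $D=(x_1-x_2)^{-1}(1-s_1)$ and $\zeta=(\xi_1-\xi_2)/(x_1-x_2)$. Then $D\xi_1=\zeta+\xi_2D$, so $D\xi_1D=\zeta D$. The left side of (4.1) becomes $(\xi_1-\xi_2)\zeta D=0$.

Let $W_n$ be the group of signed permutations, with Coxeter generators $s_0,\dots,s_{n-1}$. Define $\tau_w$ using a chosen reduced word for each $w\in W_n$. Let $T_n^{\le l}$ be the $\operatorname{Pol}_n$-span of the words of length at most $l$ in the $\tau_j$.

**Lemma 4.2.** *The elements $\tau_w$ with $\ell(w)\le l$ form a basis of $T_n^{\le l}$ over $\operatorname{Pol}_n$, on either side. If $\ell(uv)=\ell(u)+\ell(v)$, then $\tau_u\tau_v=\pm\tau_{uv}$ modulo shorter words.*

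*Proof.* Modulo shorter words, polynomials move past the $\tau_j$, the squares $\tau_j^2$ vanish, and the braid relations hold up to sign. This proves spanning and the last claim.

The ambient algebra has a $\mathbb K_n$-basis $b_w=\bar w\prod_{w(j)<0}\xi_j$, where $\bar w\in S_n$ is the permutation underlying $w$. One has $b_ub_{s_j}=\pm b_{us_j}$, except that the product is zero when $j=0$ and $us_0<u$. Expanding a reduced word therefore writes $\tau_w$ as an invertible multiple of $b_w$, plus terms $b_u$ with $\ell(u)<\ell(w)$. This proves independence. ∎

The proof shows that the relations above, together with those of $R_n$, present $T_n$. So $T_n$ has an internal grading, preserved by $d$, with $\deg\tau_0e(\mathbf i)=2(\lambda,\alpha_{i_1})$.

For $J\subset\{0,\dots,n-1\}$, let $T_J$ be the dg subalgebra generated by $\operatorname{Pol}_n$ and the $\tau_j$ with $j\in J$. By Lemma 4.2, $T_n$ is free over $T_J$ on either side, with a basis given by the $\tau_w$ for minimal coset representatives $w$. Since $d$ lowers the length filtration, it is semi-free. In particular, tensoring with $T_n$ over $T_J$ preserves quasi-isomorphisms.

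**Lemma 4.3.** *The projection $T_n\to H^0(T_n)=\Lambda_n$ is a quasi-isomorphism.*

*Proof.* As a right module over $T_{n-1}\otimes R_1$, the algebra $T_n$ has $n$ basis elements in homological degree $0$ and $n$ in degree $-1$. By induction, it is quasi-isomorphic to the two-term complex $T_n\otimes_{T_{n-1}}\Lambda_{n-1}$. The two terms are free right $\Bbbk[x_n]$-modules of the same finite rank, and the differential is $\Bbbk[x_n]$-linear. Its cokernel $\Lambda_n$ is finite dimensional, so it is injective. ∎

### 4.2. Proof of Theorem 4.1

We treat all $\beta$ of height $n$ together, since every complex below splits according to $\beta$. Compositions $\mathbf m$ of size $m\le n$ correspond bijectively to subsets $J$, via
$$J^c=\{n-m,\ n-m+m_1,\ \dots,\ n-m_k\}.$$
Then $T_J=T_{n-m}\otimes R_{\mathbf m}$ and $k=n-|J|$. The face $\partial_j$ adds to $J$ the $(j+1)$-st element of $J^c$.

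The object $M_m$ acts by the bimodule $\Lambda_n\otimes_{\Lambda_{n-m}}\Lambda_n$, and counits act by the natural surjections. Consider the maps
$$C(R_{\mathbf m};\Lambda_n\otimes_{\Lambda_{n-m}}\Lambda_n)\longleftarrow C(R_{\mathbf m};T_n\otimes_{T_{n-m}}T_n)\longrightarrow T_n\otimes_{T_J}T_n .$$
The first is a quasi-isomorphism by Lemma 4.3, because $T_n$ is semi-free over $T_{n-m}$ and $\Lambda_n$ is projective over $\Lambda_{n-m}$. The second is the augmentation of the bar resolution. It is a quasi-isomorphism because $T_n$ is semi-free over $T_J$.

Both maps commute with all faces, where the faces on the right are the natural surjections. Hence $\Omega\Lambda_n$ is quasi-isomorphic to
$$A=\bigoplus_J\,(T_n\otimes_{T_J}T_n)[n-|J|],$$
with the usual signs for a cube.

Filter $A$ by the images of $T_n\otimes T_n^{\le l}$. The $J$-th term is free over $T_n$ on the elements $1\otimes\tau_w$ such that $s_jw>w$ for all $j\in J$. Consider the face which adds $j$ to $J$. If $s_jw>w$, it sends $1\otimes\tau_w$ to the basis element with the same name. If $s_jw<w$, it sends it to a lower step of the filtration, by Lemma 4.2. The element $1\otimes d\tau_w$ also lies in a lower step.

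Thus $\operatorname{gr}A$ is a direct sum over $w\in W_n$. The summand of $w$ is a cube of copies of $T_n$ and identity maps, indexed by the subsets of $\{j\mid s_jw>w\}$. It is contractible unless $w$ is the longest element $w_\circ$. We conclude that $A$ is quasi-isomorphic to $(T_n\otimes\tau_{w_\circ})[n]$.

In a reduced word for $w_\circ$, each strand meets $\tau_0$ once and each pair of strands crosses twice. So $\tau_{w_\circ}e(\mathbf i)$ has homological degree $-n$. For $\mathbf i$ of weight $\beta$, its internal degree is
$$2(\lambda,\beta)-2\sum_{a<b}(\alpha_{i_a},\alpha_{i_b})=2(\lambda,\beta)-(\beta,\beta)+2(\rho,\beta)=c(\lambda)-c(\lambda-\beta).$$
Lemma 4.3 now finishes the proof. ∎

## 5. The eigenmaps

We continue to write $\beta=\lambda-\mu$ and $n=\operatorname{ht}\beta$.

### 5.1. Volume forms

Consider the Hochschild cycle
$$\operatorname{vol}_\beta=\sum_{\mathbf i\text{ of weight }\beta}\ \sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,\big(e(\mathbf i)\,|\,x_{\sigma(1)}e(\mathbf i)|\cdots|x_{\sigma(n)}e(\mathbf i)\big).$$
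It represents $\sum_{\mathbf i}e(\mathbf i)\,dx_1\cdots dx_n\in\operatorname{HH}_n(\operatorname{Pol}_n)$, and it has internal degree $2(\rho,\beta)$.

**Lemma 5.1.** *If $\mathbf m$ is a composition of $n$ with $n-1$ parts, then $\operatorname{vol}_\beta$ maps to zero in $\operatorname{HH}_n(R_{\mathbf m})$.*

*Proof.* The cycle $\sum_{\operatorname{ht}\beta=n}\operatorname{vol}_\beta$ is a shuffle product of $n$ one-strand cycles. By the Künneth formula we may therefore assume that $n=2$. Let $A=R(\alpha_i+\alpha_j)$. Recall that Hochschild homology is Morita invariant, that it commutes with central localization, and that inner automorphisms act trivially on it [Lo, Chapter 1].

Suppose that $i=j$. Then $A$ is a nilHecke algebra, and it suffices to work over $\mathbb Z$. There $A$ is a matrix algebra over a polynomial ring, so $\operatorname{HH}_2(A)$ is torsion-free. Conjugation by $s_1\in A$ negates $dx_1dx_2$, so this class is zero.

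Suppose that $i\neq j$. Then $z=\tau_1^2$ is a central non-zero-divisor. Lemma 2.1 gives $\operatorname{HH}_3(A;A/zA)=0$, so $z$ acts injectively on $\operatorname{HH}_2(A)$. We may thus invert $z$. Now $\tau_1$ is a unit, and conjugation by it gives $e(ij)\,dx_1dx_2=e(ji)\,dx_2dx_1$. The two summands of $\operatorname{vol}_\beta$ cancel. ∎

### 5.2. Lifting the cup

Let $M_\beta$ be the summand of $M_n$ which passes through the weight $\lambda$. The unit of the other adjunction between $E^n$ and $F^n$ is a sum of nested cups,
$$\eta_\beta\colon q^{(\lambda,\lambda)-(\mu,\mu)}\mathbb 1\to M_\beta .$$
To check the degree, note that our caps have degree zero. So an $i$-colored cup with outer weight $\nu$ has degree $(\nu+\alpha_i,\nu+\alpha_i)-(\nu,\nu)$, and these degrees telescope.

By (U1), $r\eta_\beta=\eta_\beta r$ for all $r\in R_n$. Hence $r\mapsto r\eta_\beta$ is a map of bimodules. Applying it to the coefficients of $\operatorname{vol}_\beta$ gives a chain map
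$$u_\lambda\colon\Sigma_\lambda\to C_{(1^n)}[n].$$
The target is a quotient complex of $\Omega_{\le n}$, since no other composition of size at most $n$ has $n$ parts.

**Proposition 5.2.** *In the homotopy category, $u_\lambda$ lifts uniquely to a map $\Sigma_\lambda\to\Omega_{\le n}$. Any graded linear functor on $\mathcal A$ which kills $M_\beta$ sends this lift to a null-homotopic map.*

*Proof.* Let $N$ be the kernel of $\Omega_{\le n}\to C_{(1^n)}[n]$. It has a quotient $N'=\bigoplus C_{\mathbf m}[n-1]$, where $\mathbf m$ runs over the compositions of $n$ with $n-1$ parts. Let $N''$ be the kernel of $N\to N'$. The compositions in $N$ satisfy $m+k\le2n-1$, and those in $N''$ satisfy $m+k\le2n-2$. By (3.1),
$$N\in K^{\ge-2n+1},\qquad N''\in K^{\ge-2n+2}.$$

Since $\Sigma_\lambda$ lies in degree $-2n$, we have $\operatorname{Hom}(\Sigma_\lambda,N)=0$, which gives uniqueness. The obstruction to existence lies in $\operatorname{Hom}(\Sigma_\lambda,N[1])$, and this group injects into $\operatorname{Hom}(\Sigma_\lambda,N'[1])$. There the components of the obstruction are $\pm\partial_ju_\lambda$ for $1\le j<n$. They vanish by Lemma 5.1.

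A functor which kills $M_\beta$ kills $u_\lambda$. It preserves the degree bound on $N$, so the uniqueness argument shows that it kills the lift. ∎

**Definition 5.3.** Let $a_\lambda\colon\Sigma_\lambda\to\Omega$ be this lift, followed by the inclusion of $\Omega_{\le n}$.

### 5.3. The eigenmap theorem

**Theorem 5.4.** *The complex $\operatorname{Cone}(a_\lambda)$ kills $\mathcal L(\lambda)_\mu$. Moreover, $\Omega$ is invertible.*

*Proof.* For the first claim it suffices to show that $a_\lambda$ is a quasi-isomorphism on $L=\Lambda(\beta)$. By Theorem 4.1, its source and target have cohomology of the same finite dimension, so we need only prove injectivity. Since $E^{n+1}L=0$, we have $\Omega L=\Omega_{\le n}L$. It is therefore enough to prove that $u_\lambda L$ is injective on cohomology.

The algebra $\operatorname{Pol}_n$ is a product of polynomial rings in $n$ variables. By the Koszul resolution, multiplication by the volume form identifies the $\operatorname{Pol}_n$-central elements of any bimodule with its $n$-th Hochschild homology. Under this identification, $u_\lambda L$ induces the map $\eta_\beta\colon L\to F^nE^nL$. This map is injective, because $E^n\eta_\beta$ is split injective and $E^n$ is the forgetful functor to vector spaces.

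It follows that $\Omega$ acts on each $K^b(\mathcal L(\lambda)_\mu)$ by an equivalence. By (U1), $\Omega$ has an adjoint in $K^b(\mathcal A)$. The cones of the unit and counit kill every $\mathcal L(\lambda)_\mu$, so they are contractible by Proposition 2.3. ∎

### 5.4. Comparison with the full twist

Assume here that $\mathfrak g$ is simply laced. We normalize $\Theta_i1_\nu$ so that its term in degree $-b$ is $q^bE_i^{(a)}F_i^{(b)}1_\nu$ if $\nu_i\le0$, and $q^bF_i^{(b)}E_i^{(a)}1_\nu$ if $\nu_i\ge0$, where $b-a=\nu_i$. This is the normalization in which (1.1) holds. Other conventions differ from it by shifts depending only on $i$ and $\nu$.

We use [HLLY, Theorem A]. In our normalization it says that $\Theta_{w_0}1_\nu$ acts on the derived category of $\Lambda(\lambda-\nu)$ by a $t$-exact equivalence, followed by the shift $[\operatorname{ht}(\nu-w_0\lambda)]$.

*Proof of Theorem 1.2.* Apply this result to $\nu=\mu$ and to $\nu=w_0\mu$. The two shifts add up to $[2\operatorname{ht}\lambda]$. So $\operatorname{FT}[-2\operatorname{ht}\lambda]$ preserves projective modules, and (1.1) shows that it multiplies each of them by $q^{c(\lambda)-(\mu,\mu)}$. By Theorem 5.4, the complex
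$$X=q^{-2(\mu,\rho)}\,\Omega^{-1}\operatorname{FT}1_\mu[-2\operatorname{ht}\mu]$$
satisfies $XL\simeq L$ for all $\lambda\in\mathcal P$ and $L\in\mathcal L(\lambda)_\mu$. By Proposition 2.3, $X$ is homotopy equivalent to an object of $\mathcal A$.

By (U4), $K_0(\mathcal U_\Pi)\otimes\mathbb Q(q)$ is a module for the quantum group with weights in the finite set $\Pi$. So it is a sum of modules $V(\lambda)$ with weights in $\Pi$. The class $[X]-[\mathbb 1]$ kills all of these, and hence it is zero. By Krull–Schmidt, $X\simeq\mathbb 1$. ∎

## 6. Diagonalization

The diagonalization theorem of [EH1] requires distinct homological shifts, which we do not have. Instead we build the projectors from the cell ideals, at first allowing infinite direct sums. The eigenmaps then show that these sums are unnecessary.

### 6.1. Cell idempotents

Let $U\subset\mathcal P$ be an upper set. Take a projective resolution of the functor $\operatorname{Hom}(-,\mathbb 1)$ restricted to $\mathcal I_U$. This gives a complex $\mathbf P_U$ in degrees $\le0$, whose terms are sums of objects of $\mathcal I_U$, and a triangle
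$$\mathbf P_U\to\mathbb 1\xrightarrow{\ \iota\ }\mathbf Q_U\to\mathbf P_U[1]$$
with $\operatorname{Hom}(Y,\mathbf Q_U[j])=0$ for all $Y\in\mathcal I_U$ and all $j$.

The ideal $\mathcal I_U$ is closed under adjoints. By adjunction, $\mathbf Q_UY$ and $Y\mathbf Q_U$ are acyclic for $Y\in\mathcal I_U$, hence contractible. So $\mathbf Q_U$ kills, on both sides, every bounded above complex built from $\mathcal I_U$. We record three consequences.

First, for any $X\in K^-(\widehat{\mathcal A})$ we have $\mathbf P_UX\mathbf Q_U\simeq0\simeq\mathbf Q_UX\mathbf P_U$. Therefore
$$\mathbf P_UX\simeq\mathbf P_UX\mathbf P_U\simeq X\mathbf P_U,\qquad \mathbf Q_UX\simeq\mathbf Q_UX\mathbf Q_U\simeq X\mathbf Q_U. \tag{6.1}$$

Second, the triangle is determined by the conditions that its first term is built from $\mathcal I_U$ and its third term kills $\mathcal I_U$. Indeed, two choices of the first term are both equivalent to their product. With Corollary 2.4, this gives
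$$\mathbf P_U\mathbf P_V\simeq\mathbf P_{U\cap V},\qquad\mathbf Q_U\mathbf Q_V\simeq\mathbf Q_{U\cup V}. \tag{6.2}$$

Third, for $Y,Y'\in\mathcal A$, reduction modulo $\mathcal I_U$ gives an isomorphism
$$\operatorname{Hom}(Y',\mathbf Q_UY)\cong\operatorname{Hom}_{\mathcal A/\mathcal I_U}(Y',Y). \tag{6.3}$$
To see this, note that the left side is the quotient of $\operatorname{Hom}(Y',Y)$ by the maps which factor through $\mathbf P_U^0Y$. By adjunction, every map to $Y$ from an object of $\mathcal I_U$ factors in this way.

**Definition 6.1.** Let $\mathbf P_\lambda=\mathbf P_{\ge\lambda}\mathbf Q_{>\lambda}$.

By (6.1) and (6.2), these are orthogonal idempotents which commute with every bounded above complex.

**Lemma 6.2.** *Let $U_h=\{\lambda\in\mathcal P\mid\operatorname{ht}(\lambda-\mu)\ge h\}$. There are triangles*
$$\mathbf P_{U_{h+1}}\to\mathbf P_{U_h}\to\bigoplus_{\operatorname{ht}(\lambda-\mu)=h}\mathbf P_\lambda\to\mathbf P_{U_{h+1}}[1].$$
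*Hence $\mathbb 1\simeq\bigoplus\mathbf P_\lambda$, with a twisted differential which strictly increases height.*

*Proof.* Write $\mathbf Q=\mathbf Q_{U_{h+1}}$, and let $\lambda$ run over $U_h\smallsetminus U_{h+1}$. The cone of the first map is $\mathbf P_{U_h}\mathbf Q$. By (6.2), $\mathbf P_{\ge\lambda}\mathbf Q$ is the cone of $\mathbf P_{>\lambda}\to\mathbf P_{\ge\lambda}$, which is $\mathbf P_\lambda$.

Let $Z$ be the cone of the natural map $\bigoplus_\lambda\mathbf P_{\ge\lambda}\mathbf Q\to\mathbf P_{U_h}\mathbf Q$. By (6.2), it is killed by $\mathbf P_{U_{h+1}}$ and by each $\mathbf P_{\ge\lambda}$. So $Z\simeq\mathbf Q_{U_h}Z$, and this is zero because $Z$ is built from $\mathcal I_{U_h}$. Finally, $\mathbf P_{U_0}\simeq\mathbb 1$ by Corollary 2.4. ∎

**Lemma 6.3.** $\operatorname{Cone}(a_\lambda)\mathbf P_\lambda\simeq0\simeq\mathbf P_\lambda\operatorname{Cone}(a_\lambda)$.

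*Proof.* For $Y\in\mathcal I_{\ge\lambda}$, Theorem 5.4 shows that $\operatorname{Cone}(a_\lambda)Y$ is supported on weights $>\lambda$. By Corollary 2.4,
$$\mathbf Q_{>\lambda}\operatorname{Cone}(a_\lambda)Y\simeq0. \tag{6.4}$$
Apply this to the terms of $\mathbf P_{\ge\lambda}$, and use (6.1). ∎

### 6.2. Finiteness

**Proposition 6.4.** *Each $\mathbf P_\lambda$ is homotopy equivalent to an object of $K^-(\mathcal A)$.*

*Proof.* Recall that $N\in K^-(\widehat{\mathcal A})$ is *$r$-pseudo-coherent* if it receives a map from an object of $K^b(\mathcal A)$ whose cone has cohomology only in degrees $<r$. This holds for large $r$, and it is stable under extensions. It holds for all $r$ exactly when $N$ lies in $K^-(\mathcal A)$ up to homotopy [SGA6, Exposé I].

Let $\nu_1,\dots,\nu_s$ be the elements of $\mathcal P$ whose height differs from that of $\lambda$, and let $\mathbf K=\operatorname{Cone}(a_{\nu_s})\cdots\operatorname{Cone}(a_{\nu_1})$. By Lemmas 6.2 and 6.3, $\mathbf K$ is the direct sum of the $\mathbf K\mathbf P_{\lambda'}$ with $\operatorname{ht}\lambda'=\operatorname{ht}\lambda$. So $\mathbf K\mathbf P_\lambda$ is a summand of a bounded complex over $\mathcal A$, and it lies in $K^b(\mathcal A)$.

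Put $N_0=\mathbf P_\lambda$ and $N_j=\operatorname{Cone}(a_{\nu_j})N_{j-1}$, so that $N_s=\mathbf K\mathbf P_\lambda$. Each $N_j$ is in the image of $\mathbf P_\lambda$. By Lemma 6.3, there are triangles
$$\Sigma_{\nu_j}N_{j-1}\to\Sigma_\lambda N_{j-1}\to N_j\to\Sigma_{\nu_j}N_{j-1}[1].$$
The homological shifts of the first two terms differ. Suppose that $N_j\in K^-(\mathcal A)$. Then the triangle, or a rotation of it, shows that if $N_{j-1}$ is $r$-pseudo-coherent, it is also $(r-1)$-pseudo-coherent. Hence $N_{j-1}\in K^-(\mathcal A)$, and descending induction reaches $N_0$. ∎

### 6.3. Tightness

Let $\mathcal A$ act on an additive category $\mathcal V$. We adjoin direct sums and summands to $\mathcal V$, so that $\widehat{\mathcal A}$ also acts. A bounded above complex $N$ is contractible as soon as $\operatorname{Hom}(Z,N[j])=0$ for all $j$ and all terms $Z$ of $N$, since one can then build a homotopy from the top down.

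**Proposition 6.5.** *Let $M\in K^-(\mathcal V)$ satisfy $\operatorname{Cone}(a_\lambda)M\simeq0$. Then $\mathbf P_\nu M\simeq0$ for all $\nu\ne\lambda$.*

*Proof.* Let $N=\mathbf P_\nu M$. By (6.1) and Lemma 6.3, both $a_\lambda N$ and $a_\nu N$ are homotopy equivalences.

Suppose first that $\operatorname{ht}\lambda\ne\operatorname{ht}\nu$. Then $N$ is equivalent, up to a grading shift, to a nonzero homological shift of itself. Since $N$ is bounded above, $\operatorname{Hom}(Z,N[j])=0$ for all $Z\in\mathcal V$ and all $j$. So $N\simeq0$.

Now suppose that the heights agree. Put $\mathbf Q=\mathbf Q_{>\nu}$, and let $Y\in\mathcal I_{\ge\nu}$. We claim that
$$g=\iota\otimes a_\lambda\otimes\operatorname{id}_Y\colon\ \Sigma_\lambda Y\to\mathbf Q\,\Omega\,Y$$
is null-homotopic. By (6.4), its target is equivalent to $\Sigma_\nu\mathbf QY$. The homological shifts of $\Sigma_\lambda$ and $\Sigma_\nu$ agree, so by (6.3) the claim can be checked modulo $\mathcal I_{>\nu}$. Since $\nu\not\ge\lambda$, Corollary 2.4 gives
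$$M_{\lambda-\mu}Y\in\mathcal I_{\ge\lambda}\mathcal I_{\ge\nu}\subset\mathcal I_{>\nu}.$$
The claim now follows from Proposition 5.2, applied to the functor which sends $X$ to the image of $XY$ in $\mathcal A/\mathcal I_{>\nu}$.

Let $f\colon YZ\to N[j]$ be any map, with $Z\in\mathcal V$. By the interchange law,
$$(\iota\otimes a_\lambda\otimes\operatorname{id}_{N[j]})\circ\Sigma_\lambda f=\mathbf Q\Omega f\circ(g\otimes\operatorname{id}_Z)=0.$$
The map $\iota\otimes a_\lambda\otimes\operatorname{id}_{N[j]}$ is invertible, because $a_\lambda N$ and $\iota N$ are. Hence $f=0$. The terms of $N$ are sums of objects $YZ$ of this kind, so $N\simeq0$. ∎

*Proof of Theorem 1.1.* Invertibility and (1) are Theorem 5.4, and (2) follows from (6.1). Statement (3) follows from Proposition 6.5 and Lemmas 6.2 and 6.3. By (1) and (3), $\mathbf P_\lambda$ fixes every object of $\mathcal L(\lambda)_\mu$, so it is not contractible. Together with Lemmas 6.2 and 6.3 and Proposition 6.4, this shows that we have a diagonalization.

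For (4), Lemma 6.2 shows that a complex is contractible exactly when every $\mathbf P_\lambda$ kills it. By (2), $\mathbf P_\lambda$ can be moved past each cone. If $\lambda$ is one of the $\nu_j$, then $\mathbf P_\lambda$ kills the product of the cones. If not, then by (3) and orthogonality each $\operatorname{Cone}(a_{\nu_j})$ sends noncontractible objects in the image of $\mathbf P_\lambda$ to noncontractible objects in that image. In this case $\mathbf P_\lambda$ kills the complex in (4) if and only if it kills $M$. ∎

**Remark 6.6.** One can apply the theorem to each member of a chain of Dynkin subdiagrams. The resulting idempotents commute by (2), and by (3) their products project onto the joint eigencategories. In type $A$ this gives categorified Gelfand–Tsetlin projectors in every weight.

## 7. Soergel bimodules and examples

### 7.1. Proof of Corollary 1.3

Take $\mathfrak g=\mathfrak{sl}_n$ and $\Bbbk=\mathbb R$. Let $\Pi$ be the set of compositions of $n$ into $n$ nonnegative parts, and let $\mu=(1^n)$ be the zero weight. Then $\mathcal P$ is the set of partitions $\kappa$ of $n$.

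Let $\mathsf R=\mathbb R[x_1,\dots,x_n]$. For a suitable choice of scalars, there is a 2-functor $\Gamma$ from $\mathcal U_\Pi$ to singular Soergel bimodules [KL3, §6], [MSV]. It sends a weight $\kappa$ to the invariant ring $\mathsf R^\kappa$, it sends $\mathcal A$ to Soergel bimodules, and it sends $F_iE_i1_\mu$ to $B_{s_i}$.

In the notation of [EH2], $q=(-1)$ and $\Gamma(\Theta_i1_\mu)=F(\sigma_i)[1](-1)$. Put $N=n(n-1)$. Then Theorem 1.2 gives $\Gamma(\Omega)\simeq\operatorname{FT}_n[N](-N)$. In terms of the content $\mathbf x$ and the column number $\mathbf c$ of the transposed partition,
$$c(\kappa)=N-2\mathbf x(\kappa^t),\qquad 2\operatorname{ht}\kappa=N-2\mathbf c(\kappa^t).$$
So a shift of $\Gamma(a_\kappa)$ is a map
$$\alpha_{\kappa^t}\colon\mathbb 1(2\mathbf x(\kappa^t))[-2\mathbf c(\kappa^t)]\to\operatorname{FT}_n,$$
which has the degree required in [EH2].

Next we match the cells. Up to shift, $\mathsf R\otimes_{\mathsf R^\kappa}\mathsf R$ is the indecomposable bimodule of the longest element of $S_\kappa$. It generates the tensor ideal of cells $\le\kappa^t$. It is also the image of a 1-morphism through $\kappa$, namely the one which merges the variables into blocks one at a time and then splits them again. Conversely, since $\mathsf R$ is free over $\mathsf R^\kappa$, the image of any 1-morphism through $\kappa$ lies in this ideal. Thus the summands of objects of $\Gamma(\mathcal I_U)$ are exactly the bimodules in the cells $\kappa^t$ with $\kappa\in U$.

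By Theorem 5.4 and Corollary 2.4, $\operatorname{Cone}(\alpha_{\kappa^t})$ therefore sends cell $\kappa^t$ into lower cells. This says that $\alpha_{\kappa^t}$ is a $\kappa^t$-equivalence. By the characterization in [EH2, Proposition 8.4], $\Gamma(\mathbf P_\kappa)$ is the Elias–Hogancamp projector of $\kappa^t$. In particular, it is not contractible.

Statements (2) and (3) of the corollary are now parts (3) and (4) of Theorem 1.1, applied to the action of $\mathcal A$ on Soergel bimodules. For (1), suppose that $\alpha_{\kappa^t}$ were a $\nu^t$-equivalence with $\nu\ne\kappa$. The proof of Lemma 6.3 would show that its cone kills $\Gamma(\mathbf P_\nu)$. This contradicts Proposition 6.5. ∎

### 7.2. Examples

**Two strands.** For $n=2$, only the compositions $\varnothing$ and $(1)$ contribute. Resolving $R_1=\Bbbk[x]$ gives
$$\Gamma(\Omega)\simeq\big(q^3B_s\to qB_s\to\underline{\mathsf R}\big),$$
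which is the familiar complex for $\operatorname{FT}_2$, up to shift. The eigenmaps are the inclusion of $\mathsf R$ and the cup into the leftmost term.

**The adjoint representation.** Let $\mathfrak g$ be simple and simply laced, with Coxeter number $h$ and highest root $\theta$. Let $\Pi$ consist of $0$ and the roots, and let $\mu=0$. Then $\mathcal P=\{0,\theta\}$. The full twist has eigenmaps from $\mathbb 1$ and from $q^{2h}\mathbb 1[2h-2]$, and the product of their cones is contractible. The second eigenmap is built from $h-1$ nested cups.

**A repeated eigenvalue.** For $n=6$, the weights $(4,1,1)$ and $(3,3)$ have the same eigenvalue. They correspond to the cells $(3,1,1,1)$ and $(2,2,2)$, which [EH2, §1.12] uses to illustrate the difficulty of tightness. Our two eigenmaps have the same source and target, but their cups enclose different weights. By Proposition 5.2, each one vanishes on the cell module of the other.

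## References

- [BH] A. Beliakova, K. Habiro, *A categorification of the ribbon element in quantum sl(2)*, Acta Math. Vietnam. 46 (2021).
- [BHLW] A. Beliakova, K. Habiro, A. Lauda, B. Webster, *Cyclicity for categorified quantum groups*, J. Algebra 452 (2016).
- [Ca] S. Cautis, *Clasp technology to knot homology via the affine Grassmannian*, Math. Ann. 363 (2015).
- [CK] S. Cautis, J. Kamnitzer, *Braiding via geometric Lie algebra actions*, Compos. Math. 148 (2012).
- [CR] J. Chuang, R. Rouquier, *Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification*, Ann. of Math. 167 (2008).
- [EH1] B. Elias, M. Hogancamp, *Categorical diagonalization*, arXiv:1707.04349.
- [EH2] B. Elias, M. Hogancamp, *Categorical diagonalization of full twists*, arXiv:1801.00191.
- [HLLY] I. Halacheva, A. Licata, I. Losev, O. Yacobi, *Categorical braid group actions and cactus groups*, arXiv:2101.05931.
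- [Ho] M. Hogancamp, *Idempotents in triangulated monoidal categories*, arXiv:1703.01001; *Constructing categorical idempotents*, arXiv:2002.08905.
- [HRW] M. Hogancamp, D. Rose, P. Wedrich, *A skein relation for singular Soergel bimodules*, arXiv:2107.08117.
- [Ka] S.-I. Kato, *Duality for representations of a Hecke algebra*, Proc. Amer. Math. Soc. 119 (1993).
- [KK] S.-J. Kang, M. Kashiwara, *Categorification of highest weight modules via Khovanov–Lauda–Rouquier algebras*, Invent. Math. 190 (2012).
- [KL1] M. Khovanov, A. Lauda, *A diagrammatic approach to categorification of quantum groups I*, Represent. Theory 13 (2009); *II*, Trans. Amer. Math. Soc. 363 (2011).
- [KL3] M. Khovanov, A. Lauda, *A categorification of quantum sl(n)*, Quantum Topol. 1 (2010).
- [KR] A. N. Kirillov, N. Reshetikhin, *q-Weyl group and a multiplicative formula for universal R-matrices*, Comm. Math. Phys. 134 (1990).
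- [Lo] J.-L. Loday, *Cyclic homology*, Springer, 1992.
- [Lu] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.
- [Mc] P. McNamara, *Finite dimensional representations of Khovanov–Lauda–Rouquier algebras I: finite type*, J. Reine Angew. Math. 707 (2015).
- [MSV] M. Mackaay, M. Stošić, P. Vaz, *A diagrammatic categorification of the q-Schur algebra*, Quantum Topol. 4 (2013).
- [NV] G. Naisse, P. Vaz, *2-Verma modules*, J. Reine Angew. Math. 782 (2022).
- [Ro] R. Rouquier, *2-Kac–Moody algebras*, arXiv:0812.5023.
- [Roz] L. Rozansky, *An infinite torus braid yields a categorified Jones–Wenzl projector*, Fund. Math. 225 (2014).
- [SGA6] P. Berthelot, A. Grothendieck, L. Illusie, *Théorie des intersections et théorème de Riemann–Roch*, Lecture Notes in Math. 225, Springer, 1971.
- [We] B. Webster, *Knot invariants and higher representation theory*, Mem. Amer. Math. Soc. 250 (2017).
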